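\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\B{\mathbb{B}}\def\LL{\mathbb{L}}
\def\cO{\mathcal{O}}\def\cF{\mathcal{F}}\def\cV{\mathcal{V}}
\def\cH{\mathcal{H}}\def\cM{\mathcal{M}}\def\Fl{\mathcal{FL}}
\def\fh{\mathfrak{h}}\def\fn{\mathfrak{n}}\def\fX{\mathfrak{X}}
\def\Sh{\mathrm{Sh}}\def\Spa{\mathrm{Spa}}\def\Spd{\mathrm{Spd}}
\def\GL{\mathrm{GL}}\def\Gal{\mathrm{Gal}}\def\Lie{\mathrm{Lie}}
\def\gr{\mathrm{gr}}\def\HT{\mathrm{HT}}
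\def\ov{\overline}\def\wt{\widetilde}

\begin{document}

\title{Perfectoid Shimura varieties over the reflex field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal compactification of any Shimura variety of positive dimension is perfectoid at infinite level at $p$, for every prime $p$, already over the $p$-adic completion of the reflex field. For semisimple groups the resulting space lies over no perfectoid field. We also prove that its Hodge--Tate period map is affinoid. As an application, the moduli spaces of polarized K3 surfaces over $\Q_p$ become perfectoid at infinite level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $(G,X)$ be a Shimura datum, $p$ a prime, and $K^p\subset G(\A_f^p)$ a compact open subgroup. For data of Hodge type, Scholze \cite{Sch15} showed that the tower $(\Sh_{K_pK^p})_{K_p}$ has a perfectoid limit. He conjectured the same for all data \cite{Sch16}. Shen \cite{Shen} proved this over $\C_p$ for data of abelian type, and constructed the Hodge--Tate period map in that case. Hansen and Johansson \cite{HJ} treated minimal compactifications of pre-abelian type.

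For arbitrary data, Rodr\'iguez Camargo \cite{RC2} computed the geometric Sen operator, and He \cite{He} deduced that the tower is perfectoid pointwise. Recently Partofard \cite{Pa}, for proper Shimura varieties, and Nath \cite{Na}, for all minimal compactifications, proved perfectoidness when $p$ is sufficiently large. Both use integral canonical models.

The theorems of \cite{Shen,HJ,Na} are stated over an algebraically closed field. The tower itself is defined over the completion $E$ of the reflex field at a place above $p$, and one can ask whether it is perfectoid there. For data of Hodge type this makes little difference, because the Weil pairing puts the $p$-power roots of unity inside the tower. For semisimple $G$, such as the group $\mathrm{SO}(2,19)$ attached to K3 surfaces, the constants of the whole tower are finite over $\Q_p$. The statement over $E$ is then not a formal consequence of the one over $\C_p$. Indeed, Theorem \ref{T:level} below gives towers of Shimura varieties which are perfectoid over $\C_p$ and not over $E$.

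In this paper we remove the perfectoid base field, together with the restrictions on the datum and on the prime.

\subsection{Main results and the strategy}
Write $\Sh_K\subset\Sh_K^*$ for the adic spaces over $E$ attached to the canonical model and its minimal compactification. Let $\mu$ be a Hodge cocharacter, $d\mu\in\Lie\,G_{\ov\Q_p}$ its derivative, and $\fn_\mu$ its weight one space in $\Lie\,G_{\ov\Q_p}$. Let $\Fl_G$ be the flag variety over $E$ of the parabolic subgroup with nilradical $\fn_\mu$.

\begin{theorem}\label{T:main}
Let $(G,X)$ be any Shimura datum with $\dim X>0$. Let $p$ and $K^p$ be arbitrary.
\begin{enumerate}
\item The diamond $S^*_{K^p}=\varprojlim_{K_p}\Sh^*_{K_pK^p}$, formed over $E$, is a perfectoid space. The preimage in $S^*_{K^p}$ of every affinoid open subset of every $\Sh^*_{K_pK^p}$ is affinoid perfectoid.
\item The complement $S_{K^p}$ of the boundary satisfies $S_{K^p}\sim\varprojlim_{K_p}\Sh_{K_pK^p}$ in the sense of \cite[Definition 2.4.1]{SW}.
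\item The Hodge--Tate period map extends to a map $\pi_\HT:S^*_{K^p}\to\Fl_G$ over $E$, equivariant for $G(\Q_p)$ and invariant under the Hecke action away from $p$. The space $\Fl_G$ has a basis of affinoid open subsets whose preimages are affinoid perfectoid.
\end{enumerate}
\end{theorem}

Base change gives the corresponding perfectoid spaces over $\C_p$. The next theorem identifies the obstruction to descent at intermediate levels. For a closed subgroup $H\subset K_p$, let $\Sh_{HK^p}$ be the limit of the $\Sh_{K_p'K^p}$ over the open subgroups $K_p'\supset H$.

\begin{theorem}\label{T:level}
Suppose that the centre of $G$ has no nontrivial $\R$-split $\Q$-anisotropic subtorus and that $K_pK^p$ is neat. Let $H\subset K_p$ be a closed subgroup such that $\Lie\,H\otimes\ov\Q_p$ meets every conjugate of $\fn_\mu$ trivially, for example a subgroup of a torus. Let $L$ be a closed subfield of $\C_p$ containing $E$. Then $\Sh_{HK^p,L}$ is perfectoid if and only if $L$ is perfectoid or $\Lie\,H\otimes\ov\Q_p$ contains no conjugate of $d\mu$.
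\end{theorem}

For instance, the quotient of the infinite level modular curve by the diagonal torus of $\GL_2(\Z_p)$ is perfectoid over $\C_p$ but not over $\Q_p$. Its quotient by the centre is perfectoid over $\Q_p$.

Two points are not addressed here. Along the boundary our limit is a limit of diamonds, as in \cite{HJ}, and we do not prove that functions of finite level are dense there. Nor do we discuss subgroups $H$ which fail the condition on $\fn_\mu$.

We now explain the proof. A de Rham local system on a smooth space $U$ of dimension $d$ over $\Q_p$ has $d+1$ Sen operators. Of these, $d$ come from the Kodaira--Spencer map and one from the Hodge--Tate weights. We show that their linear independence makes the associated tower perfectoid (Theorem \ref{T:criterion}). For $d=0$ this goes back to Sen's work on ramification \cite{Sen}. Over $\C_p$, a criterion of this kind was conjectured in \cite{RC1}, and it is known pointwise \cite{He} and for covers of abelian varieties \cite{BCH}. The converse implication fails \cite{QY}.

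A geometric point $\Spa\,C\to U$ has a neighbourhood in $\Spa\,C^\flat\times U$ which resembles a polydisc of dimension $d+1$. The extra direction runs along the Fargues--Fontaine curve. On such a tube the tower is, to first order, a Kummer tower whose linear terms are the Sen operators. We adjoin elements of $\cO^\flat$ which approximate the Kummer roots. They allow us to express the coordinates of $U$, and $p$ itself, more accurately by Witt vectors, and so to pass to a smaller tube. Iterating, we reach a perfectoid space. Each step is split by a version of Tate's normalized trace, and the product of the norms of these splittings is close to $1$. This forces the original tower to be perfectoid. To reach the boundary, we show that perfectoidness of a tower can be checked on a Zariski stratification.

\subsection{Overview of the paper}
Section 2 contains the general tools. Section 3 proves the criterion in terms of Sen operators. Section 4 proves the two theorems above, and Section 5 treats K3 surfaces and Calabi--Yau varieties.

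\section{Some preliminaries on towers of adic spaces}
Rigid spaces over finite extensions of $\Q_p$ are viewed over $\Q_p$ and identified with their diamonds \cite{ECD}. A \emph{space} is a spatial diamond over $\Spd\,\Q_p$, and cohomology is taken on the v-site. We use the sheaves $\cO^{\circ\circ}\subset\cO^+\subset\cO$, their tilts, and Fontaine's map $\theta:W(\cO^{\flat+})\to\cO^+$. Norms are supremum norms with $|p|=p^{-1}$. The letter $C$ denotes a complete algebraically closed extension of $\Q_p$.

\subsection{A cohomological criterion}
Call a map \emph{relatively affinoid} if its pullback to any affinoid perfectoid space is affinoid perfectoid. For a topologically nilpotent unit $a$ on a space $Y$, put $\cF_a=\cO^{\circ\circ}/a\cO^{\circ\circ}$. By \cite[Proposition 8.8]{ECD}, on an affinoid perfectoid $\Spa(R,R^+)$ this sheaf has sections $R^{\circ\circ}/aR^{\circ\circ}$ and no higher cohomology. Computing with an affinoid perfectoid hypercover of $Y$, we get
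\begin{equation}\label{E:limit}
H^1(\varprojlim Y_k,\cF_a)=\varinjlim H^1(Y_k,\cF_a)
\end{equation}
for every cofiltered system of relatively affinoid maps $Y_k\to Y$.

A \emph{tower} over an affinoid rigid space $U$ is the limit $Y=\varprojlim U_m$ of a sequence of finite $U$-spaces.

\begin{lemma}\label{L:recognize}
A tower $Y$ is affinoid perfectoid in each of the following cases.
\begin{enumerate}
\item The ring $\cO(Y)$ is perfectoid.
\item Some finite \'etale Galois cover of $Y$ is affinoid perfectoid.
\item There is a topologically nilpotent unit $\pi$ on $Y$ with $p\in\pi^3\cO^+(Y)$ and $\pi H^1(Y,\cF_{\pi^2})=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $P=\Spa(\cO(Y),\cO^+(Y))$. There is a tautological map $\alpha:Y\to P$. Since the $U_m$ are affinoid, there is also a map $\beta:P\to Y$ with $\beta\alpha=\mathrm{id}$. As $\alpha^*$ is bijective on functions, $\beta^*$ is its inverse. So $\alpha\beta$ induces the identity on $\cO(P)$, and is the identity.

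(2) The invariants of a finite group in a perfectoid Tate ring are perfectoid \cite[Theorem 3.3.25]{KL}, so (1) applies.

(3) Let $I$ be the kernel of $\cO^{\flat+}\to\cO^+/\pi$, and put $J_j=I^j\cO^{\flat\circ\circ}$. The ideal $I$ is invertible, and $I/I^3=\pi\cO^+/\pi^3$ is free over $\cO^+/\pi^2$. Hence $J_j/J_{j+2}\simeq\cF_{\pi^2}$, and the map $J_{j+1}/J_{j+3}\to J_j/J_{j+2}$ is multiplication by $\pi$. It is therefore zero on $H^1$.

Let $N_j$ be the image of $H^1(J_{j+1})\to H^1(J_j)$. By what we just saw, $N_{j+1}\to N_j$ is surjective. Since $R\varprojlim J_j=0$, we have $\varprojlim H^1(J_j)=0$. Thus $N_1=0$, and every $x\in\cO^+(Y)$ is congruent modulo $\pi\cO^{\circ\circ}$ to $y^\sharp$ for some $y\in\cO^{\flat+}(Y)$. Taking $x=\pi$, we find $\pi'\in\cO^+(Y)$ such that $\pi'^p$ is a unit multiple of $\pi$. The Frobenius map $\cO^+(Y)/\pi'\to\cO^+(Y)/\pi$ is then bijective. So $\cO(Y)$ is perfectoid by \cite[Lemmas 3.10, 3.21]{BMS}.
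\end{proof}

\subsection{Stratifications}
The cutoff argument in the next proof is in the spirit of the perfectoid Riemann extension theorem \cite{Sch15,Bh}.

\begin{proposition}\label{P:glue}
A tower $Y$ over $U$ is affinoid perfectoid in each of the following cases.
\begin{enumerate}
\item There is a continuous map from $Y$ to a profinite set with affinoid perfectoid fibres.
\item For some $g\in\cO^+(U)$, the loci $\{g=0\}$ and $\{|g|\geq|p|^m\}$, $m\geq0$, in $Y$ are all affinoid perfectoid.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{L:recognize}(2) we may adjoin $\zeta_{p^4}$. Put $\pi=\zeta_{p^4}-1$ and $\cF=\cF_{\pi^4}$. Since $\pi^6$ divides $p$, it suffices to show that $\pi^2x=0$ for every $x\in H^1(Y,\cF)$.

(1) By \eqref{E:limit}, $x$ vanishes on an open and closed neighbourhood of each fibre. So $x=0$.

(2) By \eqref{E:limit}, $x$ vanishes on $\{|g|\leq|\pi|^q\}$ for some $q$ prime to $p$. Let $Y'$ be obtained from $Y$ by adjoining $\zeta_q$ and $h=g^{1/q}$. Pullback to $Y'$ is injective on $H^1(\cF)$. For $\zeta_q$, this holds because $\Z_p[\zeta_q]$ is finite \'etale over $\Z_p$. For $h$, a section of an $\cF$-torsor can be averaged over $\mu_q$, and an invariant section descends because $\mu_q$ is transitive on geometric fibres.

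The loci $\{|h|\geq|\pi|^j\}$ in $Y'$ are affinoid perfectoid. Thus $x$ vanishes on both $\{|h|\leq|\pi|\}$ and $\{|h|\geq|\pi|\}$. It is therefore a Mayer--Vietoris boundary $\partial a$, and
\[\pi^2x=h^2y,\qquad y=\partial(\pi^2h^{-2}a).\]
Likewise $hy$ vanishes on $\{|h|\leq|\pi|^4\}$ and on $\{|h|\geq|\pi|^4\}$. So it is the boundary of a section of $\cF$ on $\{|h|=|\pi|^4\}$. That section is killed by $h$, whence $h^2y=0$.
\end{proof}

Let $\B=\Spa\,\Q_p\langle T_1,\dots,T_d\rangle$. A \emph{chart} of an affinoid $U$ is a finite \'etale map to a rational subset $V\subset\B$ on which all $|T_i|=1$. Any closed polydisc of radius in $p^\Z$ is isomorphic to $\{|T_i-1|\leq|p|\}$, so the last condition can always be arranged.

\begin{corollary}\label{C:strata}
Let $Y$ be a tower over an affinoid $U$ with a finite partition into Zariski locally closed strata. Suppose that $Y\times_UU'$ is affinoid perfectoid for every affinoid $U'$ which has a chart and is immersed in a stratum. Then $Y$ is affinoid perfectoid.
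\end{corollary}
\begin{proof}
We may assume that $U$ is reduced, and we induct on $d=\dim U$. Choose a finite map $U\to\B$. There is a nonzero $g\in\cO^+(\B)$ such that, over $\{g\neq0\}$, this map is \'etale and each connected component of the source lies in one stratum. The hypothesis applies to the components of $\{|g|\geq|p|^m\}$, and induction applies to $\{g=0\}$. Now use Proposition \ref{P:glue}(2).
\end{proof}

\subsection{Means}
\begin{definition}
Let $f:Y'\to Y$ be surjective and relatively affinoid. A \emph{mean of cost $\delta$} for $f$ is an $\cO$-linear map $\lambda:f_*\cO\to\cO$ with $\lambda(1)=1$ which has norm at most $p^\delta$ over every affinoid perfectoid space.
\end{definition}

Means are stable under base change, and their costs add under composition. If $\|\pi\|\leq p^{-\delta}$, then $\pi\lambda$ induces a map $f_*\cF_a\to\cF_a$. Hence
\begin{equation}\label{E:kernel}
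\pi\cdot\ker\big(H^1(Y,\cF_a)\to H^1(Y',\cF_a)\big)=0.
\end{equation}

\begin{lemma}\label{L:means}
Let $Y$ be a space.
\begin{enumerate}
\item Let $S'\to S$ be the limit of a sequence of finite \'etale surjections of affinoid perfectoid spaces. Let $Y\to S^\flat$ be any map of diamonds, not necessarily over $\Q_p$. Then $Y\times_{S^\flat}S'^\flat\to Y$ has means of arbitrarily small cost.
\item Let $f\in\cO^+(Y)^\times$ and $k\geq0$. Let $Y(f,k)\to Y$ parametrize the sections $s$ of $\cO^{\flat+}$ with $(s^\sharp)^{p^k}\equiv f^{p^k}\pmod p$. This map has a mean of cost $p^{-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Composing means of summable costs and extending by continuity, we reduce to a finite cover. Choose $a\in\cO^\flat(S')$ of trace $1$. Given $0<\delta<1$, replace $a$ by a $p$-power root so that $\|a^\sharp\|\leq p^\delta$ on the fibre product. Then $\|\mathrm{Tr}(a^\sharp)-1\|\leq p^{\delta-1}<1$. Take $\lambda(x)=\mathrm{Tr}(a^\sharp x)/\mathrm{Tr}(a^\sharp)$.

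(2) Over an affinoid perfectoid $\Spa(R,R^+)$, our space is a rational subset of $\Spa\,R\langle s^{1/p^\infty}\rangle$, and $R[s^{1/p^\infty}]$ is dense in its ring of functions. Put $\lambda(s^a)=f^a$ for $a\in\Z$, and $\lambda(s^a)=0$ otherwise. The bound can be checked at geometric points. There $f$ has compatible roots, so we may assume $f=1$.

The function $x=s^{1/p^j}$ ranges over the disc $|x-1|\leq|p|^{1/p^{j+k}}$, on which the powers of $x-1$ are orthogonal. Now $\lambda((x-1)^n)$ is the constant coefficient of $(x-1)^n$ in $\Z[x]/(x^{p^j}-1)$. It is therefore divisible by $p^{\lfloor n/p^j\rfloor}$. The bound follows from $n/p^{j+k}-\lfloor n/p^j\rfloor\leq p^{-k}$.
\end{proof}

On $Y(f,k)$ we have, for every $j\geq0$,
\begin{equation}\label{E:power}
\theta([s]^{p^{k+j}})\equiv f^{p^{k+j}}\pmod{p^{j+1}}.
\end{equation}

\subsection{Tubes}
We measure ramification by the size of the tubes on which a cover splits, as Abbes and Saito do in \cite{AS}. Let $S=\Spa(R,R^+)$ be affinoid perfectoid, with a map to $\B$. Choose a generator $\xi$ of the kernel of $W(R^{\flat+})\to R^+$ and lifts $c_i\in W(R^{\flat+})$ of the $T_i$. Form the product of diamonds $S^\flat\times\B$ over $\mathbb F_p$, and view it over $\Q_p$ \emph{through the second factor}. It carries the functions
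\[t_0=\theta(\xi),\qquad t_i=T_i-\theta(c_i)\quad(1\leq i\leq d).\]
For $n\geq2$, the \emph{tube} $D_n(S)$ is the locus where all $|t_i|\leq|p|^n$. It does not depend on the choices. The intersection of all the tubes is the graph of $S\to\B$, which we call the zero section. In the coordinates $u_i=t_i/p^n$, the tube is the diamond attached to $\Lambda=\Lambda^+[1/p]$, where
\[\Lambda^+=W(R^{\flat+})\langle u_0,\dots,u_d\rangle/(p^nu_0-\xi),\qquad \Lambda^+/p^n=(R^+/p^n)[u_0,\dots,u_d].\]
Its finite \'etale covers correspond to finite \'etale $\Lambda$-algebras \cite[Lemma 15.6]{ECD}.

Membership in a rational subset $V\subset\B$ depends only on the $T_i$ modulo a power of $p$. So for large $n$,
\begin{equation}\label{E:rational}
D_n(S)\times_\B V=D_n(S\times_\B V).
\end{equation}

Now take $S=\Spa(C,\cO_C)$. Evaluation on the zero section is written $F\mapsto F(0)\in C$. If $F\in\Lambda^+$ and $F(0)=1$, then $F\equiv1+\sum a_iu_i$ modulo $(u)^2$, with $a_i\in W(\cO_C^\flat)$ determined modulo $\xi$. We put $dF=\sum a_i(0)u_i$. For any choice of the $a_i$,
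\begin{equation}\label{E:taylor}
F\equiv1+\textstyle\sum a_iu_i\pmod{p^{2j}}\quad\text{on }D_{n+j}(S).
\end{equation}

\begin{lemma}\label{L:tube}
Let $S=\Spa(C,\cO_C)$ and $3\leq m\leq n-2$.
\begin{enumerate}
\item The ring $\Lambda$ is a domain and contains $\zeta_{p^m}$. Every $\Z/p^m$-torsor on $D_n(S)$ is the Kummer torsor $\kappa(F)$ of a unit $F\in\Lambda^+$ with $F(0)=1$. It splits on $D_{n+m+2}(S)$.
\item Every section of $\cO^+/p^m$ on $D_n(S)$ is congruent modulo $p^{m-3}$ to an element of $\Lambda^+$.
\item Let $a_j\in\Lambda^+$, and let $F_j$ be units as in (1). If $\sum a_j\kappa(F_j)=0$ in $H^1(D_n(S),\cO^+/p^m)$, then $\sum a_j(0)\,dF_j\equiv0\pmod{p^{m-3}}$ as a linear form in $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\ov k$ be the residue field of $C$. In $\Lambda^+$, the element $p$ is a unit multiple of a Teichm\"uller element. So every nonzero element of $\Lambda$ has the form $[b]x$, where $b\in C^\flat$ and $x\in\Lambda^+$ has nonzero reduction in $\ov k[u]$. Setting $\|[b]x\|=|b^\sharp|$ defines a multiplicative norm with unit ball $\Lambda^+$. In particular $\Lambda$ is a domain.

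We claim that $\mathrm{Pic}(\Lambda)=0$. For a submodule $N\subset\Lambda^r$, let $N^+$ be its unit ball and $\ov N\subset\ov k[u]^r$ its reduction. Lift a monic Gr\"obner basis of $\ov N$ to elements $f_i\in N^+$. There is a Teichm\"uller element $b$ with $|p|\leq\|b\|<1$ such that $f_i\bmod b$ has the same leading monomial as $\ov f_i$. Divide $x\in N^+$ by the $f_i$ modulo $b$. The remainder lies in $bN^+$. Otherwise, after rescaling, it would give a nonzero element of $\ov N$ with no monomial divisible by a leading monomial. Iterating, we see that the $f_i$ generate $N^+$.

The kernel of $\bigoplus\Lambda f_i\to N$ therefore reduces to the syzygy module of the $\ov f_i$. After $d+1$ such steps the reduction is free, by the theorems of Hilbert and Quillen--Suslin. A basis of the reduction lifts to a basis, by Nakayama's lemma. So $N$ has a finite free resolution, and taking determinants proves the claim.

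By the binomial series, every element of $1+p^{m+2}\Lambda^+$ is the $p^m$-th power of an element of $1+p^2\Lambda^+$. Hence a lift of $\zeta_{p^m}\in\cO_C/p^n$ can be corrected to a root of unity in $\Lambda$. Kummer theory now gives a unit $F$. We divide it by a Teichm\"uller element to get $F(0)=1$, and then $F$ is a unit of $\Lambda^+$. On $D_{n+m+2}(S)$ it is congruent to $1$ modulo $p^{m+2}$, so the torsor splits there.

(2) Let $\cH$ be the completed fraction field of $\Lambda$, and $\Omega$ the completion of an algebraic closure. The $u_i$ form a $p$-basis of the residue field of $\cH$. So the monomials $u^\alpha$ with $\alpha\in(\Z[1/p]\cap[0,1))^{d+1}$ are orthonormal over $\cH$. We use Ax's lemma \cite{Ax}: an element of $\Omega$ which is Galois invariant modulo $p^j$ is congruent modulo $p^{j-2}$ to an element of the ground field.

The completion of $\Lambda^+[u^{1/p^\infty}]$ is the perfectoid ring $W(\cO_C^\flat\langle u^{1/p^\infty}\rangle)/(\xi-p^n[u_0])$. By almost acyclicity, our section is represented modulo $p^{m-1}$ by an element $\sum x_\alpha u^\alpha$ of this ring, with $x_\alpha\in\Lambda^+$. By Ax's lemma and orthonormality, $p^{m-3}$ divides $x_\alpha$ for $\alpha\neq0$.

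(3) Let $J$ be the kernel of $W(\cO_\Omega^\flat)\to\cO_\Omega$. The boundary map $\cO_\cH\to H^1(\Gal_\cH,J/J^2)$ is a derivation. It kills the image of $W(\cO_C^\flat)$, whose elements have invariant lifts. We have $p(J/J^2)\subset\cO_\Omega(1)\subset J/J^2$, where $\cO_\Omega(1)$ is spanned by $[\epsilon]-1$ for $\epsilon=(1,\zeta_p,\dots)$. Multiplying by $p$ and reducing, we obtain a $W(\cO_C^\flat)$-linear derivation
\[\cO_\cH\to H^1(\Gal_\cH,\cO_\Omega/p^m).\]
It sends a unit $F$ to $pF\kappa(F)$, as one sees from the lift $[F^\flat]$. Since $\Lambda^+/p^m$ is a polynomial ring, the hypothesis gives
\[\sum_ipb_i\,\kappa(u_i)=0,\qquad b_i=u_i\sum_ja_jF_j^{-1}\frac{\partial F_j}{\partial u_i}\in\Lambda^+/p^m.\]
So this cocycle is the coboundary of some $\psi\in\cO_\Omega/p^m$. By Ax's lemma, $\psi$ is congruent modulo $p^{m-2}$ to an element $\psi'$ of $\cH(u^{1/p^m})$. For $\sigma\in\Gal_\cH$, the element $\sigma\psi'-\psi'$ has no constant term in the basis $u^\alpha$. Hence $pb_i\equiv0\pmod{p^{m-2}}$. Divide by $pu_i$ and set $u=0$.
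\end{proof}

\begin{lemma}\label{L:rigid}
Let two finite \'etale covers of $D_n(S)$ be identified along the zero section. If the identification extends over $D_n(z)$ for every geometric point $z$ of $S$, then it extends uniquely over $D_n(S)$.
\end{lemma}
\begin{proof}
Uniqueness holds because each $D_n(z)$ is connected. The ring $\Lambda$ attached to $\Spa(C,C^+)$ is independent of $C^+$, so points of higher rank impose no further condition. Finite \'etale covers commute with cofiltered limits \cite[Proposition 11.23]{ECD}. Hence the extension exists \'etale locally on $S$, and it glues by uniqueness.
\end{proof}

Let $V\subset\B$ be rational, and let $n$ be so large that \eqref{E:rational} holds. Call a finite \'etale map $V'\to V$ \emph{$n$-constant} if it splits on $D_n(z)$ for every geometric point $z$ of $V$. Lemma \ref{L:rigid} then gives canonical identifications
\begin{equation}\label{E:transport}
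D_n(S)\times_VV'=D_n(S\times_VV')
\end{equation}
for all $S$ over $V$. In particular, a map $S\to V'$ extends canonically to $D_n(S)\to V'$.

Every $V'$ is $n$-constant for large $n$. To see this, take $S\to V$ surjective. The two sides of \eqref{E:transport} agree on the intersection of the tubes, and hence on one of them.

\section{A perfectoidness criterion over $p$-adic fields}

\subsection{Sen operators}\label{S:setup}
Let $U\to V\subset\B$ be a chart. Let $U_\infty\to U$ parametrize compatible systems $\epsilon=(1,\zeta_p,\dots)$ and $T_i^\flat=(T_i,T_i^{1/p},\dots)$. It is affinoid perfectoid, and it is a torsor under $\Gamma=\Z_p^d\rtimes\Z_p^\times$. Define coordinates on $\Gamma$ by
\[\gamma(\epsilon)=\epsilon^{1+\gamma_0},\qquad\gamma(T_i^\flat)=\epsilon^{\gamma_i}T_i^\flat.\]

Let $\Pi\subset\GL_N(\Z_p)$ be a closed subgroup, $\wt U\to U$ a $\Pi$-torsor, and $\LL$ the associated local system. Write $\Pi_m$ and $\Gamma_m$ for the congruence subgroups of level $p^m$. The space
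\[S=\wt U\times_UU_\infty=\Spa(R,R^+)\]
is affinoid perfectoid.

A \emph{Sen basis} is a basis of $\LL\otimes\cO$ over $U_\infty$ in which $\Gamma$ acts through a locally analytic homomorphism $M:\Gamma\to\GL_N(\cO(U))$. In terms of the tautological basis of $\LL$ on $\wt U$, it is a matrix $P\in\GL_N(R)$ with
\begin{equation}\label{E:sen}
(g,\gamma)P=g^{-1}PM(\gamma)\qquad\text{for }(g,\gamma)\in\Pi\times\Gamma.
\end{equation}
Put $M_i=(\partial M/\partial\gamma_i)(1)$. The \emph{Sen operators} are $\Theta_i=PM_iP^{-1}$, for $0\leq i\leq d$.

\begin{theorem}\label{T:criterion}
Let $H\subset\Pi$ be a closed subgroup with Lie algebra $\fh$. Suppose that $\LL$ has a Sen basis, and that $\Theta_0,\dots,\Theta_d$ are linearly independent modulo $\fh\otimes C$ at every geometric point $\Spa\,C\to S$. Put $U_m=\wt U/H\Pi_m$. Then $Y=\varprojlim U_m$ is affinoid perfectoid, and $\bigcup_m\cO(U_m)$ is dense in $\cO(Y)$.
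\end{theorem}

The proof occupies the next two subsections. In it, $k$ is a large integer. The letter $c$ denotes constants, independent of $k$ and of any geometric point, which may change from line to line. The multiples of $k$ that appear have not been optimized.

\subsection{The tower on a small tube}
\begin{lemma}\label{L:radius}
For large $k$, the cover $S/(\Pi_{8k}\times\Gamma_{8k})\to V$ is $9k$-constant.
\end{lemma}
\begin{proof}
For $j\leq m$, the groups $\Pi_m/\Pi_{m+j}$ and $\Gamma_m/\Gamma_{m+j}$ are abelian and killed by $p^j$. Suppose that the cover of level $m$ is $n$-constant, with $n\geq m+2$. By Lemma \ref{L:tube}(1), the cover of level $m+j$ is then $(n+j+5)$-constant. Start at a fixed level and double repeatedly. We find that the cover of level $m$ is $(m+O(\log m))$-constant.
\end{proof}

On the tubes over $S$ we use $\xi=([\epsilon]-1)/([\epsilon^{1/p}]-1)$ and $c_i=[T_i^\flat]$. Consider the linear forms
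\[\eta_0=(1-\zeta_p)t_0,\qquad\eta_i=T_i^{-1}t_i\]
with coefficients in $R$. For a linear map $\ell:M_N(\Z_p)\to\Z_p$, lift the coefficients of $\sum_i\ell(\Theta_i)\eta_i$ to $W(R^{\flat+})[1/p]$. We obtain a linear form $L_\ell$ in $t_0,\dots,t_d$, which defines a function on every $D_n(S)$.

\begin{proposition}\label{P:root}
Suppose that $\ell(\fh)=0$. For large $k$, the function $1+p^{-8k}L_\ell$ has a $p^{7k}$-th root on $D_{13k}(S)\times_{U_{8k}}U_{15k}$.
\end{proposition}
\begin{proof}
Put $m=8k$, and fix a geometric point $z$ of $S$. By Lemma \ref{L:radius}, $z$ extends to a map $D_{9k}(z)\to S/(\Pi_m\times\Gamma_m)$. Let $\wt D\to D_{9k}(z)$ be the pullback of $S$, a torsor under $\Pi_m\times\Gamma_m$. The entries of $(g-1)/p^m$ and the functions $\gamma_i/p^m$ are homomorphisms from this group to $\Z/p^m$. Let $F_{ab}$ and $F_i$ be their Kummer units, as in Lemma \ref{L:tube}(1).

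We first compute $dF_i$. On $\wt D$ we have the constants $\epsilon,T_i^\flat\in C^\flat$ coming from $z$. We also have the systems $\epsilon',T_i'^\flat$ pulled back along $\wt D\to S$. An element $\gamma\in\Gamma_m$ multiplies
\[\big((\epsilon'/\epsilon)^{1/p^{2m}}\big)^\sharp\quad\text{and}\quad\big((T_i'^\flat/T_i^\flat)^{1/p^{2m}}\big)^\sharp\]
by $\zeta_{p^m}^{\gamma_0/p^m}$ and $\zeta_{p^m}^{\gamma_i/p^m}$ respectively. So we may take for $F_0$ and $F_i$ the $p^m$-th powers of these functions. Then $F_0^{p^m}=[\epsilon]^{-1}$ and $F_i^{p^m}=T_i/[T_i^\flat]$ in $\Lambda$. Hence
\[p^m\,dF_i=\eta_i(z)\qquad(0\leq i\leq d).\]

Next we compute $dF_{ab}$. Scale $P$ to be integral. For $\sigma=(g,\gamma)\in\Pi_m\times\Gamma_m$, equation \eqref{E:sen} gives
\[\sigma P-P\equiv-(g-1)P+\textstyle\sum_i\gamma_iPM_i\pmod{p^{2m-c}}.\]
In particular $P$ modulo $p^{m-c}$ descends to $D_{9k}(z)$. By Lemma \ref{L:tube}(2), on $\wt D$ we can write $P=P_0+p^{m-c}Q$ with $P_0\in M_N(\Lambda^+)$ and $Q$ integral. Substitute this into the congruence and divide by $p^{m-c}$. We see that a fixed power of $p$ kills
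\[\big(\kappa(F_{ab})\big)_{ab}\,P_0-\textstyle\sum_i\kappa(F_i)P_0M_i\]
in $H^1(D_{9k}(z),M_N(\cO^+/p^m))$. Apply Lemma \ref{L:tube}(3), and use that $P_0(0)\equiv P(z)\pmod{p^{m-c}}$ and that $P^{-1}$ is bounded. We obtain
\[(dF_{ab})_{ab}\equiv p^{-m}\textstyle\sum_i\Theta_i(z)\eta_i(z)\pmod{p^{m-c}}\]
as linear forms in $u=t/p^{9k}$.

Let $F_\ell$ be the product of powers of the $F_{ab}$ corresponding to the character $\chi(g)=\ell(g-1)/p^m$. By \eqref{E:taylor} with $j=4k$,
\[F_\ell\equiv1+p^{-8k}L_\ell\pmod{p^{8k}}\quad\text{on }D_{13k}(z).\]
The ratio of these two units is thus a $p^{7k}$-th power. By Lemma \ref{L:rigid}, the torsor on $D_{13k}(S)$ given by $\chi\bmod p^{7k}$ is the cover of $p^{7k}$-th roots of $1+p^{-8k}L_\ell$.

Finally, $D_{13k}(S)\times_{U_{8k}}U_{15k}$ is the quotient of the $\Pi_{8k}$-torsor on $D_{13k}(S)$ by $(H\cap\Pi_{8k})\Pi_{15k}$. The character $\chi\bmod p^{7k}$ vanishes on this group, because $h-1\equiv\log h\pmod{p^{16k-1}}$ and $\log h\in\fh$ for $h\in H\cap\Pi_{8k}$.
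\end{proof}

\subsection{The perfectoid construction}
Let $Z$ be a space over $V$, and let $n$ be large. A \emph{centre of precision $n$} on $Z$ is a tuple $(\xi,c_1,\dots,c_d)$ in $W(\cO^{\flat+}(Z))$ such that $\xi=[\varpi]+p\cdot(\text{unit})$ for some $\varpi$, and
\[\theta(\xi)\equiv0,\qquad\theta(c_i)\equiv T_i\pmod{p^n}.\]
Then $\varpi^\sharp$ is a unit multiple of $p$, so $(\cO^\flat(Z),\cO^{\flat+}(Z))$ is a perfectoid pair. Let $S(Z)$ be the spectrum of its untilt by $\xi$, mapped to $\B$ by the $c_i$. By construction there is a map $Z\to D_n(S(Z))$ over $\B$.

Every map of diamonds from $Z$ to an affinoid perfectoid space factors uniquely through $S(Z)^\flat$. Together with \eqref{E:rational}, this shows that $S(Z)$ lies over $V$. Together with \eqref{E:transport}, it gives the following.
\begin{itemize}
\item[$(*)$] If $Z\to V$ lifts to an $n$-constant cover $V'$, then there is a map $S(Z)\to V'$ such that the lift is the composite $Z\to D_n(S(Z))\to V'$.
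\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:criterion}]
Let $\ell_1,\dots,\ell_r$ be a basis of the linear forms on $M_N(\Z_p)$ which vanish on $\fh$. By hypothesis, the coefficient matrix of the $r$ forms $\sum_i\ell_j(\Theta_i)\eta_i$ has rank $d+1$ everywhere on $S$. So it has a left inverse over $R$. Lift this inverse to a matrix $\beta$ over $W(R^{\flat+})[1/p]$.

Fix a large $k_0$, and put
\[U'=U_\infty/\Gamma_{14k_0},\qquad V_k=U_{15k}\times_UU',\qquad Y'=\varprojlim V_k,\qquad\pi=\zeta_{p^4}-1.\]
For $k\geq k_0$ we construct a space $Z_k\to V_k$ with a centre of precision $13k$. We also construct maps $Z_{k+1}\to Z_k\times_{V_k}V_{k+1}$ with means of cost $(r+1)p^{-k}$.

\emph{The first space.} Apply Lemma \ref{L:means}(2) on $V_{k_0}$, with parameter $k_0$, to the functions $\zeta_{p^{14k_0}}$ and $T_i^{1/p^{14k_0}}$. We get a space $Z_{k_0}$ with sections $s_0,\dots,s_d$ and with a mean of cost $(d+1)p^{-k_0}$ over $V_{k_0}$. Put
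\[x=[s_0]^{p^{14k_0-1}},\qquad\xi=1+x+\dots+x^{p-1},\qquad c_i=[s_i]^{p^{14k_0}}.\]
Since $s_0-1$ is topologically nilpotent, $\xi$ has the required form. By \eqref{E:power} this is a centre of precision $13k_0$.

\emph{The inductive step.} By Lemma \ref{L:radius} and $(*)$, there is a map $S(Z_k)\to U_{8k}$. Pull back the pro-finite \'etale cover $S\to U_{8k}$ first to $S(Z_k)$, and then along $Z_k\to S(Z_k)^\flat$. By Lemma \ref{L:means}(1), the resulting cover $Z'\to Z_k$ has a mean of cost $p^{-k}$. By $(*)$ it comes with a map
\[Z'\to D_{13k}(S)\times_{U_{8k}}U_{15k}.\]
On $Z'$ we now use the centre $(\xi,c_i)$ and the coordinates $t$ pulled back from $D_{13k}(S)$.

Proposition \ref{P:root} provides units $f_j$ on $Z'$ with $f_j^{p^{7k}}=1+p^{-8k}L_{\ell_j}$. Apply Lemma \ref{L:means}(2) to them with parameter $k$. We get $Z''\to Z'$ with sections $s_1,\dots,s_r$ and a mean of cost $rp^{-k}$. By \eqref{E:power},
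\[\theta\big(p^{8k}([s_j]^{p^{7k}}-1)\big)\equiv L_{\ell_j}\pmod{p^{14k}}.\]
Moreover $\theta(\beta)(L_{\ell_j})_j\equiv t\pmod{p^{26k-c}}$, because the error is a bounded multiple of $t_0t$. Hence the vector
\[\Delta=p^{8k}\beta\cdot\big([s_j]^{p^{7k}}-1\big)_j\in p^2W(\cO^{\flat+}(Z''))^{d+1}\]
satisfies $\theta(\Delta)\equiv t\pmod{p^{14k-c}}$. So $(\xi-\Delta_0,c_1+\Delta_1,\dots,c_d+\Delta_d)$ is a centre of precision $14k-c\geq13(k+1)$. Put $Z_{k+1}=Z''\times_{V_k}V_{k+1}$.

The costs are summable. So if $k_0$ is large, each $Z_k\to V_k$ has a mean $\lambda_k$ of norm at most $|\pi|^{-1}$.

\emph{The limit.} Let $Z_\infty=\varprojlim Z_k=\varprojlim(Z_k\times_{V_k}Y')$. All transition maps are surjective, so pullback of functions is isometric. Let $A^{\flat+}$ be the closure of $\bigcup_k\cO^{\flat+}(Z_k)$ in $\cO^{\flat+}(Z_\infty)$. Let $\xi_k$ be the first member of the centre on $Z_k$. For $n\leq13k$ the map
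\[\theta:W(A^{\flat+})/(\xi_k,p^n)\to\cO^+(Z_\infty)/p^n\]
is injective. For $n=1$ this is the identification $\cO^{\flat+}/\varpi=\cO^+/p$, and the general case follows by induction on $n$. Hence $\xi_{k+1}\in(\xi_k,p^{13k})$. After rescaling by units, the $\xi_k$ therefore converge $p$-adically to an element $\xi_\infty$ of the same form, with $\theta(\xi_\infty)=0$.

It follows that $A^+=W(A^{\flat+})/\xi_\infty$ is a perfectoid ring, embedded isometrically in $\cO^+(Z_\infty)$. It contains the $T_i$, which are the limits of the $\theta(c_i)$. Put $A=A^+[1/p]$. The map $Z_\infty\to D_{13k}(S(Z_k))$ is given by $\cO^{\flat+}(Z_k)\subset A^{\flat+}$ and by the $T_i$. So it factors through $\Spa(A,A^+)$. For fixed $j$ and large $k$, the map $Z_k\to V_j$ factors through this tube, by $(*)$. Hence $\cO^+(V_j)\subset A^+$ for all $j$, and we obtain a factorization
\[Z_\infty\to\Spa(A,A^+)\to Y'.\]

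\emph{Conclusion.} Every class in $H^1(Y',\cF_{\pi^2})$ vanishes on $\Spa(A,A^+)$, and so on $Z_\infty$. By \eqref{E:limit} it vanishes on some $Z_k\times_{V_k}Y'$. By \eqref{E:kernel} it is killed by $\pi$. Lemma \ref{L:recognize}(3) shows that $Y'$ is affinoid perfectoid, and Lemma \ref{L:recognize}(2) shows that $Y$ is.

For density, let $\phi\in\cO(Y')$. Its pullback to $Z_\infty$ lies in $A$, so it can be approximated by functions $\phi'\in\cO(Z_k)$. Then $\lambda_k(\phi')\in\cO(V_k)$ and
\[\|\phi-\lambda_k(\phi')\|\leq|\pi|^{-1}\|\phi-\phi'\|.\]
Since $V_k$ is smooth, its functions in the v-topology are its ordinary functions \cite[Theorem 8.2.3]{KL}. This proves density for $Y'$. Averaging over the finite group $\Gamma/\Gamma_{14k_0}$ gives density for $Y$.
\end{proof}

\subsection{De Rham local systems}
Let $U$ be a smooth affinoid, and let $\wt U\to U$ be a $\Pi$-torsor. Suppose that $\LL$ is de Rham in the sense of \cite{Sch13}, with filtered connection $(\cV,\nabla,\mathrm{Fil})$. These data are compatible with pullback \cite{LZ}. The Kodaira--Spencer map is
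\[\gr\nabla:T_U\to\textstyle\bigoplus_j\mathcal{H}om(\gr^j\cV,\gr^{j-1}\cV).\]
Call $U$ \emph{small} if it has a chart and all $\gr^j\cV$ are free. The analytification of a smooth variety is covered by small affinoids, because an \'etale map to affine space is finite near each Berkovich point.

\begin{lemma}\label{L:deRham}
If $U$ is small, then $\LL$ has a Sen basis. It identifies $\LL\otimes\cO$ with $\gr\cV\otimes\cO$ over $U_\infty$, compatibly with tensor products. We have $M_0=-j$ on $\gr^j\cV$, and $M_i=\gr\nabla(T_i\partial/\partial T_i)$ for $i\geq1$.
\end{lemma}
\begin{proof}
Put $\tau=\log[\epsilon]$, $v_i=\log([T_i^\flat]/T_i)$ and $N_i=\gr\nabla(T_i\partial/\partial T_i)$. Over $U_\infty$ we have $\gr\,\cO\B_{\mathrm{dR}}=\cO[\tau^{\pm1},v_1,\dots,v_d]$ by \cite[Corollary 6.15]{Sch13}. The comparison isomorphism identifies $\LL\otimes\cO$ with the kernel of $\gr\nabla$ on $\gr^0(\cV\otimes\cO\B_{\mathrm{dR}})$. This kernel has the basis
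\[\exp\big(\textstyle\sum_iv_iN_i\big)\tau^{-j}x,\]
where $x$ runs through bases of the $\gr^j\cV$. Now $\gamma v_i=v_i+\gamma_i\tau$ and $\gamma\tau=(1+\gamma_0)\tau$. So $M(\gamma)=\exp(\sum_{i\geq1}\gamma_iN_i)(1+\gamma_0)^{-j}$ on $\gr^j\cV$.
\end{proof}

\begin{corollary}\label{C:deRham}
Suppose that at every point of $U$ the Kodaira--Spencer map is injective and $\gr^j\cV\neq0$ for some $j\neq0$. Then $\wt U$ is affinoid perfectoid. If $U$ is small, functions of finite level are dense in $\cO(\wt U)$.
\end{corollary}
\begin{proof}
Suppose first that $U$ is small. Then $M_0$ is nonzero of degree $0$, and $M_1,\dots,M_d$ are independent of degree $-1$. So Theorem \ref{T:criterion} applies with $H=1$.

In general, stratify $U$ so that the $\gr^j\cV$ are free on each stratum. The hypotheses pass to immersed smooth affinoids, so Corollary \ref{C:strata} applies.
\end{proof}

\section{Perfectoid Shimura varieties over the reflex field}
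We use the following theorem \cite[Theorem 1.2]{LZ}, \cite[Theorem 1.2]{DLLZ}. Suppose that the centre of $G$ is as in Theorem \ref{T:level} and that $K=K_pK^p$ is neat, so that $S_{K^p}\to\Sh_K$ is a $K_p$-torsor. Then the local system attached to any representation of $G$ is de Rham. Its filtered connection is the automorphic one, compatibly with tensor products.

In particular, for a faithful representation the Kodaira--Spencer map is injective, and the weights are given by $\mu$. So if $\mu\neq1$, Corollary \ref{C:deRham} applies to every smooth affinoid with an unramified map to $\Sh_K$.

\subsection{The minimal compactification}
Let $(G,X)$ be as in Theorem \ref{T:main}. Affinoids pull back to affinoids at deeper level, so we may shrink $K_p$. Assume that its eigenvalues in a faithful representation are congruent to $1$ modulo $p^2$. All the levels below are then neat.

We recall the boundary strata from \cite[Chapters 4, 6, 12]{Pi}. A proper admissible parabolic $Q\subset G$ has normal subgroups $U_1\subset W_1\subset P_1$. Here $W_1$ is the unipotent radical, $U_1\neq1$ is its part of weight $-2$, and $G_1=P_1/W_1$ carries the Shimura data of the boundary components. Let $X_Q$ be the union of the boundary components attached to $Q$. Conjugation and the determinant on $\Lie\,U_1$ define a surjection
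\[Q\to\ov G=G_1^{\mathrm{ad}}\times\mathbb G_m.\]
It induces a map from $X_Q$ to a Shimura datum $(\ov G,\ov X)$, which is an isomorphism on each connected component. Since $\Lie\,U_1$ has Hodge type $(-1,-1)$, the Hodge cocharacter of $(\ov G,\ov X)$ is nontrivial, even when $\dim\ov X=0$.

For $Q=G$, put $X_Q=X$ and let $(\ov G,\ov X)$ be the adjoint datum. Its cocharacter is nontrivial because $\dim X>0$.

The variety $\Sh_K^*$ is a finite disjoint union of locally closed subvarieties $M_{Q,g,K}$. They are indexed by the conjugacy classes of $Q$ and by $g\in Q(\A_f)\backslash G(\A_f)/K$, and
\[M_{Q,g,K}(\C)=Q(\Q)\backslash X_Q\times Q(\A_f)/\big(Q(\A_f)\cap gKg^{-1}\big).\]
Let $\ov K_p\subset\ov G(\Q_p)$ be the image of $Q(\Q_p)\cap gK_pg^{-1}$. Let $\ov K^p$ be a compact open subgroup containing the image of $Q(\A_f^p)\cap gK^pg^{-1}$. We get finite \'etale maps
\begin{equation}\label{E:stratum}
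M_{Q,g,K}\to\Sh_{\ov K_p\ov K^p}(\ov G,\ov X),
\end{equation}
compatible with shrinking $K_p$. By \cite[Theorem 12.3]{Pi}, the source is covered by the images of canonical models for $G_1$, under maps defined over the reflex field. By functoriality of canonical models, \eqref{E:stratum} is therefore defined over $E$.

\begin{proof}[Proof of Theorem \ref{T:main}(1) and (2)]
Let $U\subset\Sh_K^*$ be an affinoid open. By Corollary \ref{C:strata}, it suffices to treat the pullback $Y$ of $S^*_{K^p}$ to a smooth affinoid $U'$ immersed in one stratum $M=M_{Q,g,K}$.

The tower $Y$ maps to the profinite set of compatible systems of strata above $M$. By compactness of $K_p$, each such system is $(M_{Q,g',K_p'K^p})_{K_p'}$ for some $g'\in gK_p$. The associated groups $\ov K{}'_p$ shrink to $1$. So \eqref{E:stratum} makes the corresponding fibre of $Y$ pro-finite \'etale over the pullback $\ov Y$ of $S_{\ov K^p}(\ov G,\ov X)$ to $U'$. By Corollary \ref{C:deRham}, $\ov Y$ is affinoid perfectoid, and hence so is the fibre. Proposition \ref{P:glue}(1) now gives (1).

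For (2), take $Q=G$ and let $U'\subset\Sh_K$ be a small affinoid open. Write $Y=\varprojlim U'_m$, and let $\ov Y=\varprojlim\ov U_m$ be the pullback of the adjoint tower. Then $Y=\varprojlim U'_m\times_{\ov U_m}\ov Y$, so the rings $\cO(U'_m)\otimes_{\cO(\ov U_m)}\cO(\ov Y)$ have dense image in $\cO(Y)$. Functions of finite level are dense in $\cO(\ov Y)$ by Corollary \ref{C:deRham}, and hence also in $\cO(Y)$. Finally $|Y|=\varprojlim|U'_m|$ by \cite[Lemma 11.22]{ECD}.
\end{proof}

\subsection{The Hodge--Tate period map}
The map from $\Sh_K^*$ to the minimal compactification for the adjoint datum is finite. So, to prove Theorem \ref{T:main}(3), we may assume that $G$ is adjoint, provided we show that the preimages in question come from affinoids at finite level.

Fix a smooth projective toroidal compactification of $\Sh_K$. Let $S^{\mathrm{tor}}$ be the limit over $\C_p$ of its normalizations in the tower, and put $S^*=S^*_{K^p,\C_p}$. The log canonical bundle descends to an ample line bundle $\omega$ on $\Sh_K^*$ \cite[Proposition 3.4]{Mu}.

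By \cite{DLLZ} and \cite[Sections 4, 5]{RC2}, the period map $S_{K^p}\to\Fl_G$ extends over $\C_p$ to $S^{\mathrm{tor}}$. The extension pulls the anticanonical bundle of $\Fl_G$ back to $\omega$, equivariantly up to a Tate twist. The anticanonical bundle is very ample. An $E$-basis of its sections gives generating sections $s_0,\dots,s_r$ of $\omega$ on $S^{\mathrm{tor}}$. For the next lemma in the abelian type case, compare \cite[Section 4.4]{BP}.

\begin{lemma}\label{L:descend}
The sections $s_i$ descend to $S^*$.
\end{lemma}
\begin{proof}
The map $S^{\mathrm{tor}}\to S^*$ is a v-cover. So it suffices to show that $s_i/e$ is constant on its geometric fibres, where $e$ is a local generator of $\omega$ on $\Sh_K^*$. Scale $e$ so that $s_i/e$ is integral. Modulo $p^n$, this function is invariant under an open subgroup of $K_p$, so it descends to a section of $\cO^+/p^n$ at finite level. At finite level the fibres are proper and connected. The section is therefore almost constant on them, by the primitive comparison theorem \cite[Theorem 3.17]{Sch14}. Now let $n\to\infty$.
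\end{proof}

Thus $\pi_\HT$ extends to $S^*$. Two maps to $\Fl_G$ which agree on a dense open subset are equal. Hence the extension descends to $E$ and inherits the equivariance properties of the map on $S_{K^p}$.

Let $\Fl_i\subset\Fl_G$ be the affinoid where $|s_j|\leq|s_i|$ for all $j$. The rational subsets of the $\Fl_i$ form a basis of $\Fl_G$. So Theorem \ref{T:main}(3) follows from part (1) and the next proposition. Its proof builds a formal model from the $s_i$, as in \cite{Sch15}, and lifts $p$-power powers of sections, as in Witaszek's version of Keel's theorem \cite{Wi}.

\begin{proposition}
For $K_p$ small enough, $\pi_\HT^{-1}(\Fl_i)$ is the preimage of an affinoid open subset of $\Sh_K^*$.
\end{proposition}
\begin{proof}
Shrink $K_p$ and choose a finite Galois extension $E'/E$ so that $K_p\times\Gal_{E'}$ fixes each $s_i$ modulo $p^4\sum_j\cO_{\C_p}s_j$. Put $M=\Sh^*_{K,E'}$. This group is transitive on the geometric fibres of $S^*\to M$. By Ax's lemma, near each point of $M$ there are sections $s_i'$ of $\omega$ with
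\[|s_i-s_i'|\leq|p|\max_j|s_j|\]
on the fibre over that point. This is an invariant open condition, so it holds over a neighbourhood. We obtain a finite affinoid cover $(M_\alpha)$ of $M$ and such sections $s_{i,\alpha}\in\omega(M_\alpha)$.

Take the closure of $M$ in a projective space over $\cO_{E'}$, using a power of $\omega$. Blow up in the special fibre and normalize. We get a normal projective model $\fX$ on whose completion the $M_\alpha$ come from open subsets and the $s_{i,\alpha}$ span invertible sheaves. By normality these sheaves glue to a line bundle $\cM$ extending $\omega$, and $s_{i,\alpha}\equiv s_{i,\alpha'}\pmod{p\cM}$. In particular $\cM$ is globally generated, hence nef, on the special fibre.

By construction, $\fX$ has an ample line bundle $\mathcal A$ whose generic fibre is a power $\omega^a$. Replace $\mathcal A$ by a power. Fujita's vanishing theorem \cite{Fu} on the special fibre and Nakayama's lemma then give $H^1(\fX,\mathcal A\otimes\cM^n)=0$ for all $n\geq0$. Multiplication by some $p^b$ on $\cM^a$ factors through $\mathcal A$. So $p^b$ kills $H^1(\fX,\cM^n)$ for all $n\geq a$.

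The sections $s_{i,\alpha}^{p^k}$ glue modulo $p^{k+1}$. The obstruction to lifting their reduction modulo $p$ is therefore divisible by $p^k$, and it vanishes for large $k$. Let $\sigma_i\in H^0(\fX,\cM^{p^k})$ be lifts. They define a map $M\to\mathbb P^r$, which is finite because $\omega$ is ample. So the locus where $|\sigma_j|\leq|\sigma_i|$ for all $j$ is affinoid. Its preimage in $S^*$ is the locus where $s_i$ generates $\cM$, that is, $\pi_\HT^{-1}(\Fl_i)$. In particular it is stable under $\Gal(E'/E)$, and it descends to an affinoid over $E$.
\end{proof}

\begin{remark}
Suppose that $G$ is semisimple. The image of $G^{\mathrm{sc}}(\Q_p)$ is open in $G(\Q_p)$ and acts trivially on connected components. So $S^*$ has finitely many components. The proof of Lemma \ref{L:descend} shows that global functions are constant on each of them. Taking Galois invariants, we see that $\cO(S^*_{K^p})$ is finite over $E$. Hence $S^*_{K^p}$ admits no map to the spectrum of a perfectoid field.
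\end{remark}

\subsection{Intermediate levels}
\begin{proof}[Proof of Theorem \ref{T:level}]
Put $\fh=\Lie\,H$. By the Nullstellensatz, the conditions on $\fh\otimes\ov\Q_p$ are unchanged over any $C$. Let $U\subset\Sh_K$ be a small affinoid open for a faithful representation, and let $Y$ be its preimage in $\Sh_{HK^p}$.

By Lemma \ref{L:deRham} and its compatibility with tensor products, at each geometric point we have, up to conjugation by $G(C)$, that $\Theta_0=\pm d\mu$ and that $\Theta_1,\dots,\Theta_d$ form a basis of $\fn_\mu$. Every element of $d\mu+\fn_\mu$ is conjugate to $d\mu$. So if $\fh\otimes\ov\Q_p$ contains no conjugate of $d\mu$, Theorem \ref{T:criterion} shows that $Y$ is affinoid perfectoid. So is its pro-finite \'etale cover $Y_L$.

Next let $L$ be perfectoid. Apply Theorem \ref{T:criterion} to $\LL\oplus\Z_p(1)$ and the subgroup $H\times1\subset K_p\times\Z_p^\times$. Only $\Theta_0$ is nonzero on $\Z_p(1)$, so the hypothesis on $\fn_\mu$ suffices. It follows that $Y_{\C_p}$ is affinoid perfectoid. By Lemma \ref{L:means}(1), the map $Y_{\C_p}\to Y_L$ has means of arbitrarily small cost. So $Y_L$ is affinoid perfectoid by \eqref{E:kernel} and Lemma \ref{L:recognize}(3).

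Finally, suppose that $L$ is not perfectoid and that $\fh\otimes\ov\Q_p$ contains $d\mu'$ for a conjugate $\mu'$ of $\mu$. The images of the Galois conjugates of $\mu'$ generate a connected $\Q_p$-subgroup $J\subset G$. Its Lie algebra is generated by the Galois conjugates of $d\mu'$, so it lies in $\fh$. Conjugating within $J$, we may assume that $\mu'$ factors through a $\Q_p$-torus $T'\subset J$. Extend $T'$ to a maximal torus $T_p$ of $G_{\Q_p}$.

We construct a special point as in \cite[Section 1.2]{KMS}. Let $F$ be a Galois number field which splits $G$ and contains the reflex field. By weak approximation on the variety of maximal tori, there is a maximal $\Q$-torus $T\subset G$ with the following properties:
\begin{itemize}
\item $T_{\Q_p}=gT_pg^{-1}$ for some $g\in G(\Q_p)$;
\item some $h\in X$ factors through $T_\R$;
\item at auxiliary primes split in $F$, the Frobenius elements acting on $X_*(T)$ represent every conjugacy class of the Weyl group.
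\end{itemize}
By the last property, $\Gal_F$ acts on $X_*(T)$ through the whole Weyl group. So there is an embedding $\ov\Q\to\ov\Q_p$, inducing the given place of the reflex field, under which $\mu_h=g\mu'g^{-1}$.

By the reciprocity law, an open subgroup of the inertia group at this place moves the point $[h,g]\in S_{K^p}$ by right translation through $T'(\Q_p)$. Since $\Lie\,T'\subset\fh$, a smaller open subgroup fixes its image in $\Sh_{HK^p}$. Hence $\Sh_{HK^p,L}$ has a point over the completion $L'$ of a finite extension of $L^{\mathrm{ur}}$.

Perfectoidness of fields descends along finite and along unramified extensions, so $L'$ is not perfectoid. As $L'\subset\C_p$, it then contains no perfectoid field. But the completed residue fields of a perfectoid space are perfectoid. So $\Sh_{HK^p,L}$ is not perfectoid.
\end{proof}

\section{Application to K3 surfaces and Calabi--Yau varieties}

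\subsection{Polarized K3 surfaces}
Let $\mathrm M_{2d,K}$ be the moduli space of K3 surfaces with a primitive polarization of degree $2d$ and an admissible level structure $K=K_pK^p$, with $K^p$ sufficiently small. We follow the conventions of \cite[Section 4.2]{Shen}. As recalled there, the period map is an open immersion over $\Q$ into the Shimura variety for $\mathrm{SO}(2,19)$, and it is compatible with pullback as $K_p$ shrinks. The reflex field is $\Q$, so Theorem \ref{T:main} gives the following descent of Shen's space from $\C_p$ to $\Q_p$.

\begin{corollary}
There is a perfectoid space $\mathrm M_{2d,K^p}$ over $\Q_p$ with
\[\mathrm M_{2d,K^p}\sim\varprojlim_{K_p}(\mathrm M_{2d,K_pK^p,\Q_p})^{\mathrm{ad}}.\]
The preimage of every affinoid open subset at finite level is affinoid perfectoid.
\end{corollary}

\subsection{Other moduli spaces}
Our method needs neither a Shimura variety nor a global Torelli theorem.

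\begin{corollary}
Let $M$ be a smooth connected variety of positive dimension over a finite extension of $\Q_p$. Let $f:\mathcal X\to M$ be smooth and proper, and suppose that the period map in degree $i$ has everywhere injective differential. Let $M_m\to M$ be the cover of bases of $(R^if_*\Z_p/\mathrm{torsion})/p^m$. Then there is a perfectoid space $M_\infty\sim\varprojlim M_m^{\mathrm{ad}}$.
\end{corollary}
\begin{proof}
The local system is de Rham, with the Gauss--Manin connection and the Hodge filtration \cite[Theorem 8.8]{Sch13}. The Kodaira--Spencer map is injective and nonzero, so at least two weights occur. Now apply Corollary \ref{C:deRham}.
\end{proof}

By the infinitesimal Torelli theorem, this applies to the middle cohomology on any fine moduli space of polarized Calabi--Yau varieties of positive dimension.

\begin{thebibliography}{DLLZ}
\bibitem[AS]{AS} A. Abbes, T. Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. 124 (2002).
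\bibitem[Ax]{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).
\bibitem[BCH]{BCH} R. Bellovin, H. Cai, S. Howe, \emph{Characterizing perfectoid covers of abelian varieties}, with an appendix by T. He, arXiv:2501.03974.
\bibitem[Bh]{Bh} B. Bhatt, \emph{On the direct summand conjecture and its derived variant}, Invent. Math. 212 (2018).
\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[BP]{BP} G. Boxer, V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[Fu]{Fu} T. Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[HJ]{HJ} D. Hansen, C. Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, J. Lond. Math. Soc. 108 (2023).
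\bibitem[He]{He} T. He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, arXiv:2407.14488.
\bibitem[KL]{KL} K. Kedlaya, R. Liu, \emph{Relative $p$-adic Hodge theory, II: Imperfect period rings}, arXiv:1602.06899.
\bibitem[KMS]{KMS} M. Kisin, K. Madapusi Pera, S. W. Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).
\bibitem[LZ]{LZ} R. Liu, X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).
\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[Na]{Na} A. Nath, \emph{Canonical subgroups and perfectoid Shimura varieties}, arXiv:2612.42188.
\bibitem[Pa]{Pa} A. Partofard, \emph{Perfectoidness of proper Shimura varieties with limpid integral models}, arXiv:2609.33808.
\bibitem[Pi]{Pi} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209 (1990).
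\bibitem[QY]{QY} T. Qiu, J. Yu, \emph{On the surjectivity of the geometric Sen map of perfectoid torsors}, arXiv:2609.08287.
\bibitem[RC1]{RC1} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.
\bibitem[RC2]{RC2} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[S1]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013); corrigendum, 4 (2016).
\bibitem[S2]{Sch14} P. Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
\bibitem[S3]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[S4]{Sch16} P. Scholze, \emph{Perfectoid Shimura varieties}, Jpn. J. Math. 11 (2016).
\bibitem[S5]{ECD} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
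\bibitem[SW]{SW} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem[Sen]{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972).
\bibitem[Sh]{Shen} X. Shen, \emph{Perfectoid Shimura varieties of abelian type}, Int. Math. Res. Not. (2017); arXiv:1507.01824.
\bibitem[Wi]{Wi} J. Witaszek, \emph{Keel's base point free theorem and quotients in mixed characteristic}, Ann. of Math. 195 (2022).
\end{thebibliography}

\end{document}
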